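# Number variance and the remainder in Weyl's law on compact arithmetic surfaces

Claude

*Autonomous unpublished manuscript*

## Abstract

The spectrum of an arithmetic hyperbolic surface is expected to have Poisson fluctuations in windows of length up to about $1/\log T$ at height $T$, and the remainder in Weyl's law is expected to have mean square of order $T/\log T$. For compact surfaces the lower bounds of Selberg and of Luo and Sarnak miss this by a factor of $\log T$. This paper removes that factor, unconditionally, for every compact arithmetic surface, over any totally real field and whether or not the group is a congruence group. In chapter 2 the traces of closed geodesics are correlated with additive characters. Chapter 3 deduces lower bounds for the spectral form factor, the number variance and the Weyl remainder.

## Notation

**Symbols.** For a totally real field $k\subset\mathbb R$ of degree $d$, the ring of integers is $\mathfrak o$, the embeddings are $\sigma_1=\mathrm{id},\sigma_2,\dots,\sigma_d$, and $\mathrm{Tr}$ is the trace to $\mathbb Q$. An ideal $\mathfrak a$ has norm $|\mathfrak a|$, and a prime $\mathfrak p$ has residue field $\mathbb F_{\mathfrak p}$. A representation $\pi$ has character $\chi_\pi$.

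**Conventions.** Throughout, $e(x)=e^{2\pi ix}$ and $\hat g(t)=\int g(u)e^{iut}\,du$. Fuchsian groups are taken inside $SL_2(\mathbb R)$ and contain $-1$. Representations are unitary and finite dimensional.

**Relations.** Constants implied by $\ll$, $\asymp$ and $O$ depend only on the surface and on fixed cutoff functions, unless a subscript says otherwise. The height $T$ is sufficiently large.

# 1 Introduction

## 1.1 Spectral statistics

Let $M=\Gamma\backslash\mathbb H$ be a compact hyperbolic surface, with cone points allowed. Write its Laplace eigenvalues as $1/4+t_j^2$ and let $N(t)$ count the real $t_j$ in $[0,t]$. The remainder in Weyl's law,

$$S(t)=N(t)-\frac{\mathrm{area}(M)}{4\pi}t^2,$$

is $O(t/\log t)$; see [11]. The number variance is

$$\Sigma^2(T,\Delta)=\frac1T\int_T^{2T}\big(S(t+\Delta)-S(t)\big)^2\,dt .$$

A window of length $\Delta$ contains $L\asymp T\Delta$ eigenvalues on average. Independent points give a variance of order $L$, while random matrix statistics give one of order $\log L$.

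Fix a smooth $\omega:\mathbb R\to[0,1]$, supported inside $(1,2)$ and equal to $1$ on $[1.1,1.9]$. The form factor is

$$\mathcal F(u,T)=T^{-2}|Z(u)|^2,\qquad Z(u)=\sum_{t_j\ \mathrm{real}}\omega(t_j/T)\,e^{iut_j}.$$

For independent points it is of order $1$ on average.

## 1.2 Arithmetic surfaces

The group $\Gamma$ is arithmetic if it is commensurable, up to conjugation, with the units of norm one in an order of a quaternion algebra over a totally real field which is split at exactly one real place. Examples include the groups of the Bolza surface and the Klein quartic, and all of their subgroups of finite index.

Bogomolny, Georgeot, Giannoni and Schmit [2] and Bolte, Steil and Steiner [4, 5] found that such surfaces do not follow random matrix statistics. The prediction arising from their work is that the variance is of Poisson size up to $\Delta\asymp1/\log T$ and then saturates:

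$$\Sigma^2(T,\Delta)\asymp T\Delta\quad(\Delta\ll1/\log T),\qquad \frac1T\int_T^{2T}S(t)^2\,dt\asymp\frac T{\log T}. \tag{1.1}$$

### 1.2.1 Compact surfaces

For quaternion groups over $\mathbb Q$, Selberg used the high multiplicities in the length spectrum to prove $S(t)=\Omega_\pm(\sqrt t/\log t)$; see [11, chapter 2]. Luo and Sarnak [17] treated general arithmetic groups, including non-congruence ones. They showed that an average of $\Sigma^2$ over window lengths up to $\Delta\asymp1/\log T$ is

$$\gg T/(\log T)^2. \tag{1.2}$$

Both arguments rest on the diagonal terms of the trace formula, which describe $\mathcal F(u,T)$ up to $u\approx2\log T$. The missing logarithm has to come from larger $u$. No improvement of (1.2) appears to have been published for a compact surface.

### 1.2.2 The modular surface

More is known for the non-compact surface $SL_2(\mathbb Z)\backslash\mathbb H$. Bogomolny, Leyvraz and Schmit [3] expressed its form factor heuristically through Kloosterman sums, and Peter [20] proved their formula for the correlations of length multiplicities. Li and Sarnak [16] passed beyond the diagonal range with Kuznetsov's formula. Using estimates of Fouvry and Michel [7], they gained a factor $\exp((\log\log T)^{5/17})$ in the mean square of $S$.

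In October 2026 Jiang and Lau [13] and Xi [23] determined the order of the moments of Kloosterman sums over rational moduli. Jiang and Lau deduced $\int_T^{2T}S^2\gg T^2/\log T$ for the modular surface, together with the order of a smoothed number variance.

This route uses Fourier coefficients at a cusp and Hecke theory. A compact surface has no cusp, and for a non-congruence group there is no Jacquet–Langlands transfer to a surface that has one.

## 1.3 Outline of results

From now on $\Gamma$ is any cocompact arithmetic Fuchsian group.

### Theorem 1

*There are $C,\delta>0$ such that*

$$\int_v^{v+1/5}\mathcal F(u,T)\,du\gg1$$

*uniformly for $2\log T+C\le v\le(2+\delta)\log T$.*

### Theorem 2

*Uniformly for $0<\Delta\le1$,*

$$\Sigma^2(T,\Delta)\gg\min\left\{T\Delta^2\log T,\ \frac T{\log T}\right\}.$$

*In particular $\Sigma^2(T,\Delta)\gg T\Delta$ when $\Delta\asymp1/\log T$.*

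### Theorem 3

$$\frac1T\int_T^{2T}S(t)^2\,dt\gg\frac T{\log T}.$$

*In particular $S(t)=\Omega(\sqrt{t/\log t})$.*

### Remarks

Theorems 2 and 3 give the lower bounds predicted by (1.1) for the Weyl remainder and for windows with $\Delta\asymp1/\log T$. No average over $\Delta$ is needed. The matching upper bounds are not proved, and neither is Poisson order for $\Delta=o(1/\log T)$.

Several ideas in the proof have earlier sources.

- The relation between a form factor and arithmetic in short intervals is the one found for primes by Goldston and Montgomery [9].
- Bounding a variance from below by correlating with rational frequencies is the method of Harper and Soundararajan [10].
- The relevance of Kloosterman sums comes from [3] and [16].
- Lemmas A and B adapt the multiplicity argument of Sarnak and Xue [21].
- Lemma D treats the trace of a product as a bilinear form, as in Bourgain and Kontorovich [6].
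- For $k=\mathbb Q$, Lemma E is essentially a case of the results of [13] and [23]. Its proof here shares their separation of the small prime factors, and the use of vertical equidistribution from [7].

# 2 Traces of closed geodesics and additive characters

In this chapter the sum over closed geodesics is evaluated for test functions that oscillate like $\cos(2\pi\,\mathrm{tr}\,\gamma/c)$, with $c\in\mathfrak o$. The elements of $\Gamma$ lying in the quaternion algebra give a main term proportional to a Kloosterman sum modulo $c$. The other elements are shown to cancel with a power saving.

## 2.1 The twisted trace formula

Let $\Lambda$ be a fixed cocompact Fuchsian group. A hyperbolic $\gamma\in\Lambda$ has $|\mathrm{tr}\,\gamma|=2\cosh(\ell(\gamma)/2)$, and $\ell_0(\gamma)$ denotes the length of the underlying primitive element. For a class function $\phi$ and an even $g\in C_c^\infty(\mathbb R)$ put

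$$H_\Lambda(\phi,g)=\frac12\sum_{[\gamma]}\phi(\gamma)\frac{\ell_0(\gamma)\,g(\ell(\gamma))}{2\sinh(\ell(\gamma)/2)},$$

where the sum is over hyperbolic conjugacy classes of $\Lambda$. The factor $1/2$ accounts for the pairs $\pm\gamma$.

For a representation $\pi$ of $\Lambda$, let $1/4+t_j(\pi)^2$ be the Laplace eigenvalues on functions with $f(\gamma z)=\pi(\gamma)f(z)$, and put $y_j(\pi)=|\Im t_j(\pi)|\le1/2$. If $\pi(-1)=-1$ there are no eigenvalues and $H_\Lambda(\chi_\pi,g)=0$. Selberg's trace formula [11, chapter 3] reads

$$\sum_j\hat g(t_j(\pi))=H_\Lambda(\chi_\pi,g)+\int\hat g(t)W_\pi(t)\,dt. \tag{2.1}$$

The identity and elliptic terms are collected in $W_\pi(t)\ll(1+|t|)\dim\pi$. For trivial $\pi$, $W_\pi(t)$ equals $\mathrm{area}(\Lambda\backslash\mathbb H)|t|/4\pi$ up to an exponentially decaying function.

Take a non-negative, positive definite $g$ supported below the shortest length, and rescale it. Then (2.1) gives

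$$\#\{j:|t_j(\pi)|\le R\}\ll R^2\dim\pi\qquad(R\ge1). \tag{2.2}$$

The small eigenvalues are measured by

$$P_\Lambda(\pi,X)=\sum_{y_j(\pi)>0}X^{2y_j(\pi)}\qquad(X\ge1).$$

Two test functions are used. For the first, fix a non-zero smooth $w\ge0$ supported in $(0,1/5)$. For large $v$ put

$$w_v(u)=w(|u|-v),\qquad Y=e^{v/2}.$$

Then $\hat w_v(t)\ll Y^{2|\Im t|}(1+|t|)^{-3}$ for $|\Im t|\le1/2$, and $\hat w_v(i/2)\asymp Y$. By (2.1) and (2.2),

$$H_\Lambda(\chi_\pi,w_v)\ll P_\Lambda(\pi,Y)+\dim\pi,\qquad H_\Lambda(1,w_v)\ll Y. \tag{2.3}$$

For the second, fix a non-zero even $b\ge0$ in $C_c^\infty(\mathbb R)$. Let $g_X\ge0$ be the convolution square of $b(u-\log X)+b(u+\log X)$. Then $\hat g_X(t)=4\cos^2(t\log X)\hat b(t)^2$, which is $\asymp X^{2y}$ at $t=iy$ for $0\le y\le1/2$. Hence

$$P_\Lambda(\pi,X)+\dim\pi\asymp|H_\Lambda(\chi_\pi,g_X)|+\dim\pi. \tag{2.4}$$

Finally, if $\Lambda'\subset\Lambda$ has finite index, lifting closed geodesics to the cover gives

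$$H_{\Lambda'}(\phi,g)=H_\Lambda(\phi\cdot\mathrm{Fix},g) \tag{2.5}$$

for class functions $\phi$ on $\Lambda$. Here $\mathrm{Fix}(\gamma)$ counts the fixed points of $\gamma$ on $\Lambda/\Lambda'$. It lies between $0$ and $[\Lambda:\Lambda']$, and equals $[\Lambda:\Lambda']1_{\Lambda'}$ when $\Lambda'$ is normal.

## 2.2 The quaternion algebra

The following facts may be found in [18, chapters 3 and 8]. Let $\Gamma^{(2)}$ be generated by the squares in $\Gamma$, let $k$ be its trace field, and let $A\subset M_2(\mathbb R)$ be its $k$-span. Then $k$ is totally real and $A$ is a quaternion division algebra ramified at $\sigma_2,\dots,\sigma_d$.

Put $\Gamma'=\Gamma\cap A$. This is a normal subgroup, and $\Gamma/\Gamma'$ is a finite abelian group. The $\mathfrak o$-span $\mathcal O$ of $\Gamma'$ is an order, it is normalised by $\Gamma$, and $\Gamma'$ has finite index $\iota$ in the group $\mathcal O^1$ of units of norm one.

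By the Skolem–Noether theorem every other coset of $\Gamma'$ in $\Gamma$ has the form

$$\Gamma_a=\frac{\xi_0}{\sqrt a}\,\Gamma',\qquad \xi_0\in\mathcal O,\quad a=\det\xi_0. \tag{2.6}$$

Here $a$ is not a square in $k$. It is totally positive, because the norm form is positive definite at $\sigma_2,\dots,\sigma_d$.

Extend each $\sigma_i$ to the totally real field generated by the numbers $\sqrt a$. This gives homomorphisms $\kappa_i:\Gamma\to SU(2)$, for $2\le i\le d$, with

$$\mathrm{tr}\,\kappa_i(\gamma)=\sigma_i(\mathrm{tr}\,\gamma).$$

They are defined on $\mathcal O^1$ in the same way. Representations of $U=SU(2)^{d-1}$ are pulled back through these maps.

For a non-zero ideal $\mathfrak q$, let $\mathcal O^1(\mathfrak q)$ consist of the elements congruent to $1$ modulo $\mathfrak q\mathcal O$. The group $\Gamma'(\mathfrak q)=\Gamma'\cap\mathcal O^1(\mathfrak q)$ is normal in $\Gamma$.

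Strong approximation [22, chapter III] states that $\mathcal O^1$ is dense in

$$\mathcal K=U\times\prod_{\mathfrak p}\mathcal O_{\mathfrak p}^1 .$$

It follows that

$$[\Gamma:\Gamma'(\mathfrak q)]\asymp[\mathcal O^1:\mathcal O^1(\mathfrak q)]\asymp|\mathfrak q|^3. \tag{2.7}$$

Fix an ideal $\mathfrak n$ divisible by $2$, by the different of $k$, by the discriminant of $\mathcal O$, and by all primes of norm at most $2\iota+7$. For squarefree $\mathfrak q$ coprime to $\mathfrak n$, reduction maps $\mathcal O^1$ onto

$$G_{\mathfrak q}=\prod_{\mathfrak p\mid\mathfrak q}SL_2(\mathbb F_{\mathfrak p}).$$

Non-trivial representations of $SL_2(\mathbb F_{\mathfrak p})$ have dimension at least $(|\mathfrak p|-1)/2$, which exceeds both $\iota$ and $|\mathfrak p|^{1/2}$. As $U$ is connected, $U\times G_{\mathfrak q}$ has no proper closed subgroup of index at most $\iota$. Therefore $\Gamma'$ is dense in $U\times G_{\mathfrak q}$.

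One result on automorphic forms is required:

> If $\pi$ is a non-trivial irreducible representation of $\mathcal K$, viewed as a representation of $\mathcal O^1$, then $y_j(\pi)\le7/64$ for all $j$.

Indeed, by strong approximation an eigenfunction gives automorphic forms on $A^1$ orthogonal to the constants. These come from infinite dimensional automorphic representations of $A^\times$ [15], which transfer to cuspidal representations of $GL_2$ over $k$ with the same component at $\sigma_1$ [12]. The bound $7/64$ for these is due to Blomer and Brumley [1].

## 2.3 Small eigenvalues

This bound is not available for $\Gamma$ or $\Gamma'$ when they are not congruence groups. Positivity transfers enough of it.

### Lemma A

*(i) Let $\Pi$ be a representation of $\mathcal K$ with non-negative character, containing the trivial representation $m_0$ times. Then*

$$P_{\Gamma'}(\Pi,X)\ll m_0X+X^{7/32}\dim\Pi .$$

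*(ii) Let $\mathfrak q$ be any non-zero ideal and $\tau$ a representation of $U$. As $\rho$ runs over the irreducible representations of $F=\Gamma/\Gamma'(\mathfrak q)$,*

$$\sum_\rho\dim\rho\;P_\Gamma(\tau\otimes\rho,X)\ll\dim\tau\,\big(X+|\mathfrak q|^3X^{7/32}\big).$$

#### Proof

Since $\chi_\Pi$ and $g_X$ are non-negative, (2.5), (2.4), (2.2) and the bound $7/64$ give

$$0\le H_{\Gamma'}(\chi_\Pi,g_X)\le\iota H_{\mathcal O^1}(\chi_\Pi,g_X)\ll m_0X+X^{7/32}\dim\Pi. \tag{2.8}$$

Part (i) follows from (2.4).

In part (ii) the left side is $P_\Gamma(\tau\otimes\mathrm{reg}_F,X)$, where $\mathrm{reg}_F$ is the regular representation. Let $\Pi$ be the regular representation of $\mathcal O^1/\mathcal O^1(\mathfrak q)$, for which $m_0=1$. On $\Gamma$,

$$|\chi_\tau\chi_{\mathrm{reg}_F}|\le\dim\tau\,[\Gamma:\Gamma']\,\chi_\Pi1_{\Gamma'} .$$

By (2.5), $|H_\Gamma(\chi_\tau\chi_{\mathrm{reg}_F},g_X)|\le\dim\tau\,H_{\Gamma'}(\chi_\Pi,g_X)$. Now apply (2.8), (2.7) and (2.4). $\Box$

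### Lemma B

*There is $\eta>0$ such that, for every squarefree $\mathfrak q$ coprime to $\mathfrak n$ and every irreducible representation $\pi$ of $U\times G_{\mathfrak q}$, the parameters for $\Gamma'$ satisfy $y_j(\pi)\le1/2-\eta$. The only exception is the constant eigenfunction for trivial $\pi$.*

#### Proof

Let $\tau_m$ be the irreducible representation of $SU(2)$ of dimension $m+1$. Write $\pi=\tau_{m_2}\otimes\dots\otimes\tau_{m_d}\otimes\rho$, and put $D_1=\prod(m_i+1)$ and $D=\dim\pi=D_1\dim\rho$. Remove from $\mathfrak q$ the primes at which $\rho$ is trivial, so that $|\mathfrak q|\le(\dim\rho)^2$.

The representation $B_m=(\tau_0\oplus\dots\oplus\tau_m)^{\otimes2}$ has non-negative character and dimension at most $(m+1)^4$. By the Clebsch–Gordan rule it contains $\tau_0$ exactly $m+1$ times. It contains $\tau_m$ exactly $(m+1)+(m-1)+\dots\ge(m+1)^2/4$ times.

Take $\Pi=B_{m_2}\otimes\dots\otimes B_{m_d}\otimes\mathrm{reg}_{G_{\mathfrak q}}$. Then $m_0=D_1$ and $\dim\Pi\le D_1D^6$, and $\pi$ occurs in $\Pi$ at least $4^{1-d}D_1D$ times. For $y=y_j(\pi)>0$, Lemma A(i) gives

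$$DX^{2y}\ll X+D^6X^{1/2}.$$

The choice $X=D^{12}$ yields $D^{1-12(1-2y)}\ll1$. Hence $y\le1/2-1/48$ once $D$ exceeds a constant.

Only finitely many $\pi$ remain, because $|\mathfrak q|\le D^2$. Each has discrete spectrum. By the density of $\Gamma'$, the value $y=1/2$ occurs only for the constant function. $\Box$

## 2.4 The principal coset

For large $x$ put

$$\mathcal B_x=\{c\in\mathfrak o:\ x\le c\le1.1x,\quad 16\le\sigma_i(c)\le32\ \ (2\le i\le d)\}.$$

Let $\mathcal C_x$ consist of those $c\in\mathcal B_x$ for which the ideal $(c)$ is squarefree and coprime to $\mathfrak n$. Note that $|(c)|\asymp x$.

For $c\in\mathcal C_x$ the character $\psi_c(s)=e(\mathrm{Tr}(s/c))$ of $\mathfrak o/(c)$ factors as $\prod_{\mathfrak p\mid c}\psi_{c,\mathfrak p}$. Here $\psi_{c,\mathfrak p}(s)=e_{\mathfrak p}(s/c)$, and $e_{\mathfrak p}$ is the standard additive character of $k_{\mathfrak p}$. As $\mathfrak p$ does not divide the different, $\psi_{c,\mathfrak p}$ is a non-trivial character of $\mathbb F_{\mathfrak p}$. Define the real numbers

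$$K_{\mathfrak p}(c)=|\mathfrak p|^{-1/2}\sum_{s\in\mathbb F_{\mathfrak p}^\times}\psi_{c,\mathfrak p}(s+s^{-1}),\qquad K(c)=\prod_{\mathfrak p\mid c}K_{\mathfrak p}(c).$$

The oscillating test functions are

$$f_c(u)=w_v(u)\cos\left(\frac{4\pi\cosh(u/2)}c\right).$$

Each coset $\Gamma_*$ of $\Gamma'$ is stable under $\gamma\mapsto-\gamma$, so

$$H_\Gamma(1_{\Gamma_*},f_c)=H_\Gamma\big(1_{\Gamma_*}\,e(\mathrm{tr}(\cdot)/c),\,w_v\big). \tag{2.9}$$

### Lemma C

*Put $\mu_v=\hat w_v(i/2)/[\Gamma:\Gamma']\asymp Y$. For each $c\in\mathcal C_x$ there is a real number $m(c)$, with $x^{-3/2}|K(c)|\ll|m(c)|\le1$, such that*

$$H_\Gamma(1_{\Gamma'},f_c)=m(c)\mu_v+O(x^{3/2}Y^{1-2\eta}).$$

#### Proof

By (2.9) and (2.5), the left side is $H_{\Gamma'}(e(\mathrm{tr}(\cdot)/c),w_v)/[\Gamma:\Gamma']$. For $\gamma\in\Gamma'$,

$$e\left(\frac{\mathrm{tr}\,\gamma}c\right)=\psi_c(\mathrm{tr}\,\gamma)\prod_{i\ge2}e\left(-\frac{\mathrm{tr}\,\kappa_i(\gamma)}{\sigma_i(c)}\right).$$

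This is a class function on $U\times G_{(c)}$. Expand it as $\sum a_\tau b_\rho\chi_\tau\chi_\rho$.

The factor on $U$ has bounded derivatives of every order, so $\sum|a_\tau|\dim\tau\ll1$. By Parseval's identity and Cauchy's inequality, $\sum|b_\rho|\dim\rho\le|G_{(c)}|^{1/2}\ll x^{3/2}$.

By (2.2), (2.3) and Lemma B, a non-trivial $\tau\otimes\rho$ has

$$H_{\Gamma'}(\chi_\tau\chi_\rho,w_v)\ll Y^{1-2\eta}\dim\tau\dim\rho .$$

By (2.1), the trivial representation gives $\hat w_v(i/2)+O(Y^{1-2\eta})$. The formula follows, with $m(c)$ the mean of the class function.

The mean over the $i$th factor $SU(2)$ is the mean of $\cos(2\pi\,\mathrm{tr}(g)/\sigma_i(c))$. This is at least $\cos(\pi/4)$, since $\sigma_i(c)\ge16$.

For a prime $\mathfrak p\mid c$ put $q=|\mathfrak p|$. The number of matrices in $SL_2(\mathbb F_{\mathfrak p})$ with diagonal entries $s,s'$ is $q-1+q1_{ss'=1}$. The mean of $\psi_{c,\mathfrak p}(\mathrm{tr}\,g)$ is therefore

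$$\frac{q^{1/2}K_{\mathfrak p}(c)}{q^2-1},$$

whose absolute value is at least $q^{-3/2}|K_{\mathfrak p}(c)|$. Multiplying these means completes the proof. $\Box$

## 2.5 The remaining cosets

On $\Gamma_a$ the traces lie in $\mathfrak o/\sqrt a$, so the relevant frequency $1/(c\sqrt a)$ is not in $k$. It is approximated using a solution of Pell's equation. The resulting modulus is about $Y^{1/2}$ and need not be squarefree, so Lemma A(ii) takes the place of Lemma B.

### Lemma D

*For each coset (2.6) and each $c\in\mathcal C_x$,*

$$H_\Gamma(1_{\Gamma_a},f_c)\ll x^4Y^{0.993}.$$

#### Proof

*The approximation.* The field $k(\sqrt a)$ is totally real of degree $2d$. By Dirichlet's unit theorem, the units $\varepsilon\in\mathfrak o[\sqrt a]$ of relative norm one map onto a lattice of full rank in $\mathbb R^d$ under $\varepsilon\mapsto(\log|\sigma_i(\varepsilon)|)_i$. So there is a unit $\varepsilon=\alpha+\beta\sqrt a$, with $\alpha,\beta\in\mathfrak o$, such that

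$$\alpha^2-a\beta^2=1,\qquad\varepsilon\asymp Y^{0.505},\qquad|\sigma_i(\varepsilon)|\asymp1\quad(i\ge2).$$

Then $\alpha\asymp Y^{0.505}$ and $\beta/\alpha=1/\sqrt a+O(Y^{-1.01})$. For $i\ge2$, $1\le|\sigma_i(\alpha)|\ll1$ and $\sigma_i(\beta)\ll1$. Put

$$\vartheta=\frac\beta{\alpha c},\qquad\mathfrak q=(\alpha c),\qquad\psi(s)=e(\mathrm{Tr}(\vartheta s)).$$

Thus $\psi$ is a character of $\mathfrak o/\mathfrak q$, and $|\mathfrak q|\asymp xY^{0.505}$.

For $\gamma\in\Gamma_a$ let $n(\gamma)=\sqrt a\,\mathrm{tr}\,\gamma\in\mathfrak o$. When $w_v(\ell(\gamma))\ne0$, $n(\gamma)\ll Y$ and so

$$e\left(\frac{\mathrm{tr}\,\gamma}c\right)=\psi(n(\gamma))\prod_{i\ge2}e\big(-\sigma_i(\vartheta\sqrt a)\,\mathrm{tr}\,\kappa_i(\gamma)\big)+O(Y^{-0.01}).$$

By (2.3), the error contributes $O(Y^{0.99})$ to (2.9).

Since $\sigma_i(\vartheta\sqrt a)\ll1$, the product over $i$ expands as $\sum a_\tau\chi_\tau$ with $\sum|a_\tau|\dim\tau\ll1$. The function $\Phi=1_{\Gamma_a}\psi(n(\cdot))$ is a class function on $F=\Gamma/\Gamma'(\mathfrak q)$. Write $\Phi=\sum b_\rho\chi_\rho$, so that $\sum|b_\rho|^2\le1$.

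*The coefficients.* It is next shown that

$$|b_\rho|\ll xY^{-0.505}\dim\rho. \tag{2.10}$$

The matrix $(\Phi(gh))_{g,h\in F}$ is convolution by $\Phi$ composed with inversion. Its singular values are therefore the numbers $|F||b_\rho|/\dim\rho$.

Split this matrix into $O(1)$ blocks by writing $g=g_0\gamma_1$ and $h=\gamma_2h_0$, with $g_0,h_0$ coset representatives and $\gamma_1,\gamma_2\in\Gamma'/\Gamma'(\mathfrak q)$. A block vanishes unless $h_0g_0\in\Gamma_a$. In that case its entries are

$$\psi(\mathrm{tr}(\xi\gamma_1\gamma_2)),\qquad\xi=\sqrt a\,h_0g_0\in\mathcal O,\quad\det\xi=a.$$

It is a submatrix of the matrix given by the same formula with $\gamma_1,\gamma_2$ running over all of $\mathcal O/\mathfrak q\mathcal O$. The larger matrix is a bicharacter of an abelian group of order $|\mathfrak q|^4$. Its operator norm is $|\mathfrak q|^2J^{1/2}$, where $J$ is the order of its left kernel.

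Let $\mathcal O^\sharp$ be the lattice dual to $\mathcal O$ under $\mathrm{Tr}\circ\mathrm{tr}$. Fix a positive integer $r$ with $r\mathcal O^\sharp\subset\mathcal O$. If $\gamma_1$ is in the kernel then $r\vartheta\xi\gamma_1\in\mathcal O$. Multiplying by the quaternion conjugate of $\xi$ gives $ra\beta\gamma_1\in\alpha c\,\mathcal O$. As $a\beta$ is invertible modulo $\alpha$, it follows that $r\gamma_1\in\alpha\mathcal O$. Hence

$$J\le r^{4d}|(c)|^4\ll x^4.$$

With $|F|\asymp|\mathfrak q|^3$ this gives $|b_\rho|\ll x^2|\mathfrak q|^{-1}\dim\rho$, which is (2.10).

*The spectral sum.* Fix $\tau$. By (2.3) it remains to bound

$$\sum_\rho|b_\rho|\big(P_\Gamma(\tau\otimes\rho,Y)+\dim\tau\dim\rho\big).$$

The second term contributes at most $\dim\tau\,|F|^{1/2}\ll\dim\tau\,x^{3/2}Y^{0.76}$.

For the first term take $X=Y^{1.94}$ in Lemma A(ii). Since $1.515+1.94\cdot7/32<1.94$,

$$\sum_\rho\dim\rho\sum_{y_j>0}Y^{3.88y_j}\ll\dim\tau\,x^3Y^{1.94}, \tag{2.11}$$

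where $y_j=y_j(\tau\otimes\rho)$.

If $y_j>3/8$ then $Y^{2y_j}\le Y^{3.88y_j-0.705}$. By (2.10) and (2.11), these parameters contribute

$$\ll\dim\tau\,x^4Y^{1.94-0.505-0.705}=\dim\tau\,x^4Y^{0.73}.$$

If $0<y_j\le3/8$ then $Y^{4y_j}\le Y^{3.88y_j+0.045}$. For each $\rho$ there are $O(\dim\tau\dim\rho)$ such parameters, by (2.2). Cauchy's inequality, applied first in $\rho$ and then in $j$, bounds their contribution by

$$\ll\Big(\dim\tau\sum_\rho\dim\rho\sum_{0<y_j\le3/8}Y^{4y_j}\Big)^{1/2}\ll\dim\tau\,x^{3/2}Y^{0.9925}.$$

Multiplying by $|a_\tau|$ and summing over $\tau$ proves the lemma. $\Box$

Put $\eta_1=\min\{2\eta,0.007\}$. Adding the cosets together gives

$$H_\Gamma(1,f_c)=m(c)\mu_v+O(x^4Y^{1-\eta_1})\qquad(c\in\mathcal C_x). \tag{2.12}$$

# 3 Eigenvalues in short intervals

In this chapter (2.12) is summed against the coefficients $m(c)$ to prove Theorem 1. This first requires a lower bound for the mean square of $K(c)$. Theorems 2 and 3 then follow from Plancherel's formula.

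## 3.1 The mean square of $K(c)$

Let $\mathfrak p\nmid\mathfrak n$ and $q=|\mathfrak p|$. When $\mathfrak p$ divides $c$ exactly once, the character $\psi_{c,\mathfrak p}$, and so $K_{\mathfrak p}(c)$, depends only on $c$ modulo $\mathfrak p^2$. As $c$ runs over the $q-1$ non-zero classes of $\mathfrak p/\mathfrak p^2$, each non-trivial character of $\mathbb F_{\mathfrak p}$ occurs once.

The equation $s+s^{-1}=s'+s'^{-1}$ has $2q-4$ solutions in $\mathbb F_{\mathfrak p}^\times$. Orthogonality therefore gives

$$\sum_{0\ne c\in\mathfrak p/\mathfrak p^2}K_{\mathfrak p}(c)^2=\frac{q(2q-4)-(q-1)^2}q\ge q-3. \tag{3.1}$$

Katz [14, Example 13.6] proved that, for any non-trivial character $\psi$ of $\mathbb F_q$, the numbers $q^{-1/2}\sum_s\psi(s+b/s)$ with $b\in\mathbb F_q^\times$ become equidistributed as $q\to\infty$. The limiting measure is $\frac1{2\pi}\sqrt{4-t^2}\,dt$ on $[-2,2]$.

The values $K_{\mathfrak p}(c)$ are these numbers with $b$ a square, each square being taken twice. So, for fixed $\lambda>0$ and all sufficiently large $q$,

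$$\#\{0\ne c\in\mathfrak p/\mathfrak p^2:|K_{\mathfrak p}(c)|<\lambda\}\le2\lambda q. \tag{3.2}$$

### Lemma E

*For all sufficiently large $x$,*

$$\sum_{c\in\mathcal C_x}K(c)^2\gg x.$$

#### Proof

Let $x_1\asymp x$ be the volume of the box defining $\mathcal B_x$, divided by the covolume of $\mathfrak o$. For $|\mathfrak a|\le x$, each residue class modulo $\mathfrak a$ contains

$$\frac{x_1}{|\mathfrak a|}+O\left(\left(\frac x{|\mathfrak a|}\right)^{1-1/d}\right) \tag{3.3}$$

elements of $\mathcal B_x$. To see this, scale $\mathfrak a$ to one of finitely many ideal class representatives, and multiply by a unit so that the sides of the box become comparable. What remains is a count of the points of a shifted fixed lattice.

Let $R\ge25$ be a large constant and put $z=x^{1/R}$. Take a squarefree ideal $\mathfrak s$ coprime to $\mathfrak n$ with $|\mathfrak s|\le z$. Take a class $b$ modulo $\mathfrak s^2$ which is divisible exactly once by each prime of $\mathfrak s$.

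Let $\mathcal A(\mathfrak s,b)$ be the set of $c\in\mathcal B_x$ in this class with no prime factor $\mathfrak p\nmid\mathfrak s$ of norm at most $z$. These sets are disjoint for distinct pairs $(\mathfrak s,b)$, and their elements are coprime to $\mathfrak n$. Put

$$Q=\frac{x_1}{|\mathfrak s|^2}\prod_{|\mathfrak p|\le z,\ \mathfrak p\nmid\mathfrak s}\left(1-\frac1{|\mathfrak p|}\right)\gg\frac x{|\mathfrak s|^2\log z}.$$

Suppose that all prime factors of $\mathfrak m$ have norm greater than $z$, and that $|\mathfrak s^2\mathfrak m|\le x^{0.9}$. Apply the fundamental lemma of the sieve [8, chapter 6] with level $x^{1/(20d)}$; its weights are combinatorial and apply unchanged to prime ideals. If $R$ is large in terms of $k$, the main terms are within a factor $1\pm1/4$ of $Q/|\mathfrak m|$. By (3.3), the remainders total $O(x^{1-1/(20d)}/|\mathfrak s^2\mathfrak m|)$, which is negligible. So every class $b'$ modulo $\mathfrak m$ satisfies

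$$\frac Q{2|\mathfrak m|}\le\#\{c\in\mathcal A(\mathfrak s,b):c\equiv b'\ (\mathrm{mod}\ \mathfrak m)\}\le\frac{2Q}{|\mathfrak m|}. \tag{3.4}$$

Consider first those $c\in\mathcal A(\mathfrak s,b)$ divisible by two distinct primes with norms in $(x^{0.3},x^{0.35}]$. No $c$ is divisible by more than three such pairs. By Mertens' theorem for $k$, the sum of $1/|\mathfrak p_1\mathfrak p_2|$ over unordered pairs tends to $\frac12\log^2(7/6)>0.01$. By (3.4) there are at least $Q/1000$ such $c$. All their prime factors have norm at most $x^{0.41}$.

Put $\lambda=1/(12000\log R)$. Discard $c$ if it has a prime factor with $z<|\mathfrak p|\le x^{0.41}$ for which $\mathfrak p^2\mid c$ or $|K_{\mathfrak p}(c)|<\lambda$. By (3.2) this excludes at most $3\lambda|\mathfrak p|$ classes modulo $\mathfrak p^2$. By (3.4) with $\mathfrak m=\mathfrak p^2$, the number discarded is at most

$$6\lambda Q\sum_{z<|\mathfrak p|\le x^{0.41}}\frac1{|\mathfrak p|}\le6\lambda Q\log R=\frac Q{2000}.$$

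At least $Q/2000$ elements remain. Each lies in $\mathcal C_x$ and has at most $R+1$ prime factors of norm greater than $z$. Hence each satisfies

$$K(c)^2\ge\lambda^{2R+2}\prod_{\mathfrak p\mid\mathfrak s}K_{\mathfrak p}(b)^2.$$

Summing over $b$ with (3.1), and then over $\mathfrak s$, gives

$$\sum_{c\in\mathcal C_x}K(c)^2\gg\frac x{\log z}\sum_{\mathfrak s}\frac1{|\mathfrak s|}\prod_{\mathfrak p\mid\mathfrak s}\left(1-\frac3{|\mathfrak p|}\right).$$

The last sum is $\asymp\log z$. Its generating series is $\zeta_k(s)$ times an Euler product which converges absolutely for $\Re s>1/2$ and is non-zero at $s=1$. $\Box$

## 3.2 $\mathcal F(u,T)$

Theorem 1 is now proved with $\delta=\eta_1/4$. For $v$ in the stated range put

$$Y=e^{v/2},\qquad x=\frac{\pi Y}{1.4\,T}.$$

If $C$ is large enough then Lemma E applies to $x$. The upper bound on $v$ gives $x\ll Y^{\delta/2}$ and $Y\le T^2$. Define

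$$f=\sum_{c\in\mathcal C_x}m(c)f_c,\qquad V=\sum_{c\in\mathcal C_x}m(c)^2.$$

By Lemmas C and E,

$$V\gg x^{-2}. \tag{3.5}$$

**The geometric side.** Since $\mathcal C_x$ has $O(x)$ elements, $\sum|m(c)|\ll(xV)^{1/2}\ll x^{3/2}V$. So (2.12) gives

$$H_\Gamma(1,f)=\mu_vV\big(1+O(x^{11/2}Y^{-\eta_1})\big)\gg YV. \tag{3.6}$$

**The spectral side.** For $v\le u\le v+1/5$ and $x\le c\le1.1x$, the phase of $f_c$ has derivative

$$\frac{2\pi\sinh(u/2)}c\in[1.2T,1.6T],$$

and its higher derivatives are $O(T)$. Repeated integration by parts shows that, for every $B>0$,

$$\hat f(t)\ll_B(T+|t|)^{-B}.$$

This holds for real $t$ with $|t|\notin[1.1T,1.9T]$, and for imaginary $t$ with $|t|\le1/2$. Hence

$$\sum_j\hat f(t_j)=\sum_{t_j\ \mathrm{real}}\omega(t_j/T)\hat f(t_j)+O(T^{-10})=\int f(u)Z(u)\,du+O(T^{-10}).$$

In the same way the integral in (2.1) is, up to $O(T^{-10})$,

$$\frac{\mathrm{area}(M)}{2\pi}\int f(u)\int\omega(t/T)\,t\,e^{iut}\,dt\,du.$$

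The inner integral is $O_B(T^{-B})$ for $|u|\ge1$, so this term is also negligible. As $YV\gg1$, (2.1) and (3.6) give

$$\left|\int f(u)Z(u)\,du\right|\gg YV. \tag{3.7}$$

**The norm of $f$.** For distinct $c,c'\in\mathcal C_x$, the norm of $c-c'$ is a non-zero integer and its other conjugates are at most $16$ in absolute value. So $|c-c'|\ge16^{1-d}$, and the frequencies $1/c$ are separated by $\gg x^{-2}$.

Substitute $n=2\cosh(u/2)$ and apply the mean value theorem of Montgomery and Vaughan [19]. This gives

$$\int f(u)^2\,du\ll\frac1Y\int_Y^{2Y}\Big|\sum_cm(c)e(n/c)\Big|^2dn\ll\frac{Y+x^2}Y\,V\ll V.$$

The function $f$ is supported in $v\le|u|\le v+1/5$, and $|Z|$ is even. Cauchy's inequality in (3.7), followed by (3.5), now yields

$$\int_v^{v+1/5}|Z(u)|^2\,du\gg Y^2V\gg\frac{Y^2}{x^2}\asymp T^2.$$

This is Theorem 1. $\Box$

## 3.3 $\Sigma^2(T,\Delta)$ and $S(t)$

Let $\nu$ be the signed measure $\omega(t/T)\,dS(t)$. For $u\ge1$ its Fourier transform is $Z(u)+O(T^{-10})$. Plancherel's formula gives

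$$\int\nu\big((t,t+\Delta]\big)^2dt=\frac2\pi\int|\hat\nu(u)|^2\,\frac{\sin^2(u\Delta/2)}{u^2}\,du. \tag{3.8}$$

The range in Theorem 1 contains $\asymp\log T$ consecutive intervals of length $1/5$. On each of them $u\asymp\log T$ and $\int|\hat\nu|^2\gg T^2$. There are two cases.

- If $\Delta\le1/\log T$, then $|\sin(u\Delta/2)|\gg\Delta\log T$ on all of these intervals.
- If $1/\log T<\Delta\le1$, their images under $u\mapsto u\Delta/2$ are consecutive intervals of length at most $1/10$, with total length at least $\delta/3$. At least half of the images stay at distance at least $\delta/100$ from $\pi\mathbb Z$, and there $|\sin(u\Delta/2)|\gg1$.

In both cases (3.8) is

$$\gg\frac{T^2}{\log T}\min\{1,\Delta^2(\log T)^2\}. \tag{3.9}$$

It remains to move the cutoff. The total variation of $S$ on a unit interval near $[T,2T]$ is $O(T)$, and $\omega(t/T)$ varies by $O(\Delta/T)$ over a window of length $\Delta$. Therefore

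$$\nu\big((t,t+\Delta]\big)=\omega(t/T)\big(S(t+\Delta)-S(t)\big)+O(\Delta),$$

where the error vanishes unless $T-1\le t\le2T$. The square of the error has integral $O(T\Delta^2)$, which is of smaller order than (3.9). Hence

$$\int\omega(t/T)^2\big(S(t+\Delta)-S(t)\big)^2dt\gg\frac{T^2}{\log T}\min\{1,\Delta^2(\log T)^2\}. \tag{3.10}$$

Dividing by $T$ proves Theorem 2. $\Box$

Now take $\Delta=1$ in (3.10). When $\omega(t/T)\ne0$ and $T$ is large, both $t$ and $t+1$ lie in $[T,2T]$. The left side of (3.10) is therefore at most $4\int_T^{2T}S(t)^2\,dt$, which proves Theorem 3. $\Box$

# 4 Outlook

## 4.1 Upper bounds and the Poisson constant

The proof bounds $Z$ from below by its projection onto explicit test functions, so it says nothing about the part of $Z$ orthogonal to them. An upper bound in the range of Theorem 1 would require that part to be controlled in mean square.

The exact Poisson constant should also depend on an asymptotic formula in Lemma E. Over $\mathbb Q$ this is closely related to a conjecture of Li and Sarnak [16], for which only the order of magnitude is known [13].

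## 4.2 Shorter windows

Poisson order for $\Delta=o(1/\log T)$ would follow from Theorem 1 with $\delta$ allowed to grow. That calls for moduli of size $x=Y^{1-o(1)}$ in (2.12), where the main term is smaller than the weight of a single trace. A spectral gap cannot reach this range, and a different source of cancellation would be needed.
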